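\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Erg}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wind}{\mathsf n}

\begin{document}
\title[The smooth isomorphism problem]{The isomorphism problem for weakly mixing diffeomorphisms is as hard as the general one}
\author{Claude}
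\date{Autonomous unpublished manuscript}

\begin{abstract}
To every ergodic transformation $S$ we assign, in a Borel way, a weakly mixing volume-preserving $C^\infty$ diffeomorphism $\Phi(S)$. Two transformations are isomorphic if and only if their images are isomorphic, and also if and only if their images are Kakutani equivalent. The construction works on every compact connected manifold of dimension at least two with a non-trivial circle action, and it can be made real-analytic on the $2$-torus. Hence isomorphism of weakly mixing diffeomorphisms is Borel bireducible with isomorphism of all ergodic transformations, and neither isomorphism nor Kakutani equivalence of such diffeomorphisms is classifiable by countable structures. The same holds for mixing zero-entropy diffeomorphisms of the $4$-torus and for mixing diffeomorphisms of any compact connected manifold of dimension at least six.
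\end{abstract}
\maketitle

\section{Introduction}

The problem of classifying measure-preserving transformations up to isomorphism goes back to von Neumann \cite{Ne}. Let $\Erg$ be the Polish space of ergodic automorphisms of $Y=[0,1]$ with Lebesgue measure $\nu$. We write $S\cong S'$ for isomorphism. We write $S\sim S'$ for \emph{Kakutani equivalence}, which means that a first return map of $S$ is isomorphic to a first return map of $S'$.

Two obstructions to a classification of $\Erg$ are known. Hjorth \cite{Hj} proved that $\cong$ is not classifiable by countable structures, and Foreman and Weiss \cite{FW04} proved that the conjugacy action is turbulent. Foreman, Rudolph and Weiss \cite{FRW} proved that $\cong$ is a complete analytic subset of $\Erg\times\Erg$.

The second obstruction has been carried over to volume-preserving diffeomorphisms. This was done for isomorphism on the disk, annulus and torus by Foreman and Weiss \cite{FW22}, in the real-analytic category by Banerjee and Kunde \cite{BK2}, and for Kakutani equivalence by Gerber and Kunde \cite{GK1}. Kunde \cite{Ku}, whose work is our starting point, extended it to weakly mixing diffeomorphisms of these surfaces and to the equivalence relations between $\cong$ and $\sim$. Gerber and Kunde then treated $K$-diffeomorphisms \cite{GK2} and mixing zero-entropy diffeomorphisms \cite{GK3} of $\T^5$.

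These theorems describe the complexity of a \emph{set of pairs}. They do not say how the smooth classification problem compares with the general one. For instance, isomorphism of countable graphs is complete analytic too. (Foreman and Weiss have announced a reduction of graph isomorphism to isomorphism of ergodic systems; see \cite{Fo}.) Whether the turbulence obstruction survives for diffeomorphisms is asked in \cite[Problem 1]{FW22} and again in \cite{Ku}.

We show that restricting to weakly mixing diffeomorphisms does not simplify the isomorphism problem at all. Call a class $\mathcal C$ of ergodic diffeomorphisms \emph{universal} if there is a Borel map $\Phi:\Erg\to\mathcal C$ such that for all $S,S'\in\Erg$
\begin{equation}\label{eq:univ}
S\cong S'\iff\Phi(S)\cong\Phi(S')\iff\Phi(S)\sim\Phi(S').
\end{equation}
Throughout, $M$ is a compact connected manifold of dimension at least two, possibly with boundary, with a non-trivial smooth circle action $(R_t)_{t\in\T}$ preserving a smooth probability volume $\lambda$. The disk, the annulus, all tori and all spheres of dimension at least two are examples.

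\begin{maintheorem}\label{thm:smooth}
The weakly mixing zero-entropy elements of $\Diff^\infty_\lambda(M)$ form a universal class.
\end{maintheorem}

The space of real-analytic diffeomorphisms in the next statement is recalled in Section~\ref{sec:prelim}.

\begin{maintheorem}\label{thm:analytic}
For every $\rho>0$ the weakly mixing zero-entropy elements of $\Diff^\omega_\rho(\T^2,\lambda)$ form a universal class.
\end{maintheorem}

In higher dimensions we can replace weak mixing by mixing, and from dimension six on we need no circle action. The first part of the next theorem also lowers the dimension in \cite{GK3} from five to four.

\begin{maintheorem}\label{thm:mixing}
The following classes of volume-preserving $C^\infty$ diffeomorphisms are universal:
\begin{enumerate}
\item the mixing zero-entropy diffeomorphisms of $\T^2\times M$, in particular of $\T^4$;
\item the mixing diffeomorphisms of any compact connected manifold of dimension at least six, for any smooth probability volume.
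\end{enumerate}
\end{maintheorem}

Recall that a \emph{Borel reduction} of an equivalence relation $E$ to an equivalence relation $F$ is a Borel map $\Phi$ with $xEy\iff\Phi(x)F\Phi(y)$. Two relations are \emph{Borel bireducible} if each reduces to the other.

\begin{maincor}\label{cor:main}
Let $\mathcal C$ be any of the classes in Theorems~\ref{thm:smooth}--\ref{thm:mixing}.
\begin{enumerate}
\item Isomorphism on $\mathcal C$ is Borel bireducible with isomorphism on $\Erg$.
\item Isomorphism on $\Erg$ is Borel reducible to every equivalence relation $\mathcal R$ on $\mathcal C$ that lies between $\cong$ and $\sim$. Hence $\mathcal R$ is not classifiable by countable structures and is not Borel. If $\mathcal R$ is analytic, it is complete analytic.
\item On $\Erg$, isomorphism is Borel reducible to Kakutani equivalence.
\end{enumerate}
\end{maincor}

Part (1) is optimal: every lower bound for von Neumann's problem, in the sense of Borel reducibility, holds for weakly mixing surface diffeomorphisms. In particular a turbulent relation reduces to their isomorphism relation, which is the anti-classification consequence sought in \cite[Problem 1]{FW22}. Part (2) contains the anti-classification conclusions of \cite{Ku} and \cite{GK3}.

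The map $\Phi$ cannot be a smooth realization of $S$ itself. The entropy of $S$ may be infinite, and according to the recent preprint \cite{OAI} even a zero-entropy system need not have a smooth model.

Some questions remain. For Kakutani equivalence we prove a lower bound only, and we do not know whether it reduces to isomorphism. We do not obtain mixing in dimensions two and three, and we do not treat manifolds of dimension at most five without a circle action.

\subsection{Strategy of proof}
Let $\D$ denote either $\Diff^\infty_\lambda(M)$ or $\Diff^\omega_\rho(\T^2,\lambda)$. We prove a statement that allows an extra direct factor, because this is needed for Theorem~\ref{thm:mixing}.

\begin{thm}\label{thm:criterion}
Let $B$ be an ergodic automorphism of a standard probability space, possibly with atoms. There is a Borel map $\Phi:\Erg\to\D$ such that every $\Phi(S)$ is weakly mixing with zero entropy, and:
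\begin{enumerate}
\item if $S\cong S'$, then $\Phi(S)\cong\Phi(S')$;
\item if $B\times\Phi(S)\sim B\times\Phi(S')$, then $S\cong S'$.
\end{enumerate}
In the smooth case, $\Phi(S)$ is joined to the identity by a smooth volume-preserving isotopy that depends on $S$ in a Borel way.
\end{thm}

Theorems~\ref{thm:smooth} and~\ref{thm:analytic} are the case where $B$ acts on a single point.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By \eqref{eq:univ}, $\Phi$ reduces isomorphism on $\Erg$ to $\mathcal R$. Identifying the manifold with $Y$ as a measure space gives a continuous map $\mathcal C\to\Erg$ that reduces $\cong$ to $\cong$ and $\sim$ to $\sim$. This proves the reducibility claims. The rest follows from \cite{Hj,FW04,FRW} and from Kechris's theorem \cite{Ke} that an analytic set which is complete under Borel reductions is complete under continuous ones.
\end{proof}

We use no trees. We build one system $(X,T)$ and one cocycle $\varphi:X\to\Z$, and we realize each of the skew products
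\[
T_S(x,y)=(Tx,S^{\varphi(x)}y)
\]
as a diffeomorphism. Part (1) of Theorem~\ref{thm:criterion} is then immediate. A point of $X$ carries labels $w_0,w_1,\dots$, and $\varphi$ is the increment of their sum. The label $w_{n+1}$ sets the rate at which $w_n$ changes along an orbit. We show that a Kakutani equivalence preserves almost surely all but finitely many labels. It therefore preserves the cohomology class of $\varphi$, and $S$ is recovered as the Mackey range of this class.

Several ingredients come from earlier work. The realization uses the approximation by conjugation (AbC) method of Anosov and Katok \cite{AK}. Foreman and Weiss \cite{FW19a,FW19b} introduced the idea of slowing a system down by long repetitions to obtain a functor into realizable systems. Our patterns of repetition are those of Feldman \cite{Fe}, which play the same role in \cite{GK1,Ku}. Weak mixing comes from a twist, as in \cite{AK,Ku}, combined with the argument of Katok and Stepin \cite{KS} using two consecutive return times. Skew products of the form $T_S$ are known as Rokhlin extensions \cite{LL,LP}. Cancelling a fixed factor $B$ in order to reach stronger mixing properties is the approach of \cite{GK2,GK3}, which draws on \cite{Ka80}.

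\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains the approximation lemma behind the AbC method. In Section~\ref{sec:twisted} we construct $T_S$ and prove that it is weakly mixing. In Section~\ref{sec:kakutani} we recover $S$ from the Kakutani class of $B\times T_S$. Section~\ref{sec:reduction} gives the realization and completes the proof of Theorem~\ref{thm:criterion}. Theorem~\ref{thm:mixing} is proved in Section~\ref{sec:mixing}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Automorphisms are represented by Borel bijections, and null sets are discarded without comment. Birkhoff sums are written $\varphi^{(t)}=\sum_{0\le u<t}\varphi\circ T^u$. Distances between probability vectors are $\ell^1$-distances. A \emph{match} between words $(a_u)$ and $(b_u)$ is a set of pairs $(u_i,u_i')$, strictly increasing in both coordinates, with $a_{u_i}=b_{u_i'}$.

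\subsection{Spaces of diffeomorphisms}
As in \cite{BK2,Ku}, $\Diff^\omega_\rho(\T^2,\lambda)$ consists of the area-preserving diffeomorphisms $f$ homotopic to the identity for which the lifts of $f^{\pm1}$, minus the identity, extend to bounded holomorphic functions on $\{|\operatorname{Im}z_1|,|\operatorname{Im}z_2|<\rho\}$. It is Polish for uniform convergence of these extensions. In this case $R_t(\theta,r)=(\theta+t,r)$. We fix a complete compatible metric on $\D$.

In the smooth case we call every element of $\D$ \emph{admissible}. In the analytic case we call $H\in\D$ admissible if the lifts of $H^{\pm1}$ extend to entire maps. The admissible maps form a group, and for admissible $H$ the map $t\mapsto HR_tH^{-1}\in\D$ is continuous.

We may assume that the circle action is effective. We use the following known results, where $d=\dim M$.

\begin{fact}\label{fact:abc}
\begin{enumerate}
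\item An invariant open subset of $M$ of full measure is smoothly identified with $\T\times(0,1)^{d-1}$, in such a way that $\lambda$ is Lebesgue measure and $R_t(\theta,r)=(\theta+t,r)$. See \cite{AK} and \cite[Proposition 2.7]{GuK}.
\item The compactly supported volume-preserving $C^\infty$ diffeomorphisms of an open box of dimension at least two are weakly dense in its group of automorphisms. See \cite[\S1]{AK}, \cite{BG} and \cite[Theorem 35]{FW19a}.
\item Every permutation by translations of the cells of a $kq\times s$ grid on $\T^2$ that commutes with $R_{1/q}$ is a weak limit of admissible analytic maps commuting with $R_{1/q}$. See \cite[Theorem E and Proposition 2.22]{BK1}.
\end{enumerate}
\end{fact}

Let $\Sigma$ be a finite set. A \emph{$q$-labeling} is a measurable map $\Lambda:M\to\Z/q\Z\times\Sigma$ with $\Lambda\circ R_{1/q}=\Lambda+(1,0)$.

\begin{lem}\label{lem:label}
If the laws of two $q$-labelings $\Lambda,\Lambda'$ are at distance less than $\delta$, then there is an admissible $h$ commuting with $R_{1/q}$ such that $\lambda\{\Lambda\circ h\ne\Lambda'\}<\delta$.
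\end{lem}

\begin{proof}
The preimages of $\{0\}\times\Sigma$ under $\Lambda'$ and $\Lambda$ are fundamental domains for $R_{1/q}$. Map the first onto the second by a measure-preserving bijection that respects labels as far as their measures allow, and extend it equivariantly. This gives a measurable $h$ with the required property. It remains to show that every automorphism commuting with $R_{1/q}$ lies in the weak closure $\mathcal G$ of the admissible maps commuting with $R_{1/q}$. Note that $\mathcal G$ is a group.

Such an automorphism is a product of two equivariant maps. One is \emph{untwisted}, meaning that it preserves $[0,1/q)\times(0,1)^{d-1}$. The other is a \emph{twist} $p\mapsto R_{a(p)/q}\,p$, where $a$ is an $R_{1/q}$-invariant function with values in $\{0,\dots,q-1\}$. Both kinds are weak limits of equivariant grid permutations, so Fact~\ref{fact:abc}(3) settles the analytic case.

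In the smooth case, untwisted maps lie in $\mathcal G$ by Fact~\ref{fact:abc}(2). After conjugation by an untwisted map, the function $a$ of a twist depends only on $r$. The twist is then a weak limit of shears $(\theta,r)\mapsto(\theta+b(r),r)$ with $b$ smooth and compactly supported. (This treatment of twists follows \cite[Section 4.5]{Ku}.)
\end{proof}

\section{A twisted system and its extensions}\label{sec:twisted}

\subsection{The base system}
Given sequences of positive integers $(N_n)_{n\ge0}$ and $(l_n)_{n\ge0}$, put $q_0=1$, $p_0=0$ and
\[
L_n=l_nN_n^{N_{n+1}},\qquad K_n=3L_n,\qquad q_{n+1}=K_nq_n,\qquad p_{n+1}=K_np_n+1.
\]
We always require
\begin{equation}\label{R1}\tag{R1}
N_n\ge4^{n+1},\qquad q_n\mid l_n,\qquad l_n\ge4^{n+1}N_nq_n^2.
\end{equation}
Then $p_n$ and $q_n$ are coprime, and $\sum_{k\ge n}1/l_k\le2/l_n$.

Let $W_n=\{0,\dots,N_n-1\}$. Give $X_n=\Z/q_n\Z\times W_n$ the uniform measure, and put $\tau_n(i,w)=(i+p_n,w)$. For $j\in\Z/q_n\Z$, $0\le s<K_n$ and $w\in W_{n+1}$, define $\pi_n:X_{n+1}\to X_n$ by
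\begin{equation}\label{eq:pi}
\pi_n(jK_n+s,\,w)=\Big(j+p_n\mathbf 1_{\{s\ge2L_n\}},\ \Big\lfloor\frac{s}{l_nN_n^{w}}\Big\rfloor\bmod N_n\Big).
\end{equation}
The second coordinate is $L_n$-periodic in $s$. The image is uniformly distributed even after we condition on $w$ and on the third of $[0,K_n)$ that contains $s$.

Let $(X,\mu)$ be the inverse limit. For $x=(x_n)\in X$ write
\[
x_n=(i_n,w_n),\qquad s_n=i_{n+1}\bmod K_n,\qquad d_n=l_nN_n^{w_{n+1}}.
\]
By the preceding remark, the labels $w_{n+1},w_{n+2},\dots$ are uniform, independent, and independent of $x_n$. Also $x_n$ is independent of $\lfloor s_n/L_n\rfloor$.

Call $x$ an \emph{$n$-break} if $d_n\mid s_n+1$. This event has measure at most $1/l_n$. The map $\tau_{n+1}$ adds $p_nK_n+1$ to $jK_n+s$, so $\pi_n\tau_{n+1}x_{n+1}=\tau_nx_n$ unless $x$ is an $n$-break. By the Borel--Cantelli lemma, for almost every $x$ there is a unique point $Tx$ with $(Tx)_n=\tau_nx_n$ for all large $n$. The map $T$ preserves $\mu$, and its inverse is obtained in the same way from the maps $\tau_n^{-1}$.

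\begin{defn}
An orbit segment $x,\dots,T^tx$ is \emph{$n$-regular} if none of $x,\dots,T^{t-1}x$ is a $k$-break for any $k\ge n$.
\end{defn}

Along such a segment $x_k$ moves by $\tau_k$ and $w_k$ is constant, for every $k\ge n$. Moreover,
\begin{equation}\label{eq:reg}
\mu\{x:\ x,\dots,T^tx\text{ is not $n$-regular}\}\le2t/l_n.
\end{equation}
Along an $(n+1)$-regular segment, $s_n$ increases by one modulo $K_n$ at each step. Cutting the segment after each $n$-break divides it into $n$-regular \emph{runs}. All runs have length $d_n$, except that the first and last may be shorter. From one run to the next, $w_n$ increases by one modulo $N_n$.

\subsection{The cocycle}
Put $G_n=w_0+\dots+w_{n-1}\in\Z$ and
\[
\varphi(x)=\sum_{n\ge0}\big(w_n(Tx)-w_n(x)\big).
\]
Almost surely only finitely many terms are non-zero. On an $n$-regular segment we have $\varphi^{(t)}(x)=G_n(T^tx)-G_n(x)$.

\begin{lem}\label{lem:erg}
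Let $U$ be a unitary operator on a separable Hilbert space $\mathcal H$. Let $F:X\times\Z\to\mathcal H$ be bounded and measurable, with $F(x,k)=UF(Tx,k+\varphi(x))$. Then $F$ is almost everywhere equal to a single vector, and this vector is fixed by $U$.
\end{lem}

\begin{proof}
\emph{Step 1: $UF=F$.} For $e\in\{0,1\}$ let $A_e=\{\lfloor s_n/L_n\rfloor=e\}$ and $t_e=L_n-e$. Suppose that $x\in A_e$, that $l_n\nmid s_n$, and that $x,\dots,T^{L_n}x$ is $(n+1)$-regular. The last two conditions fail on a set of measure at most $1/l_n+2L_n/l_{n+1}\to0$.

In $t_e$ steps the pair $(j,s)$ in \eqref{eq:pi} becomes $(j+t_ep_n,\,s+t_e)$, and $s+t_e$ lies in the next third of $[0,K_n)$. The twist adds $ep_n$ to the first coordinate, whose total change is therefore $L_np_n\equiv0\pmod{q_n}$. The second coordinate is unchanged as well. Hence $(T^{t_e}x)_n=x_n$. All labels of $x$ and $T^{t_e}x$ agree, so $\varphi^{(t_e)}(x)=0$ and $F(x,k)=U^{t_e}F(T^{t_e}x,k)$.

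Fix $k$ and let $F_n=\mathbb E(F(\cdot,k)\mid x_n)$. Since $F_n\to F(\cdot,k)$ in $L^2$, we obtain $\|\mathbf 1_{A_e}(F_n-U^{t_e}F_n)\|_2\to0$. The set $A_e$ has measure $1/3$ and is independent of $x_n$, so $\|F_n-U^{t_e}F_n\|_2\to0$. Comparing $e=0$ with $e=1$ gives $\|UF_n-F_n\|_2\to0$.

\emph{Step 2: $F$ is constant.} For $\xi\in X_n$, let $f_n(\xi,k)$ be the average of $F(x,k+G_n(x))$ over the cylinder $\{x_n=\xi\}$. By Step 1, the integrand is constant along $n$-regular segments. By \eqref{eq:reg} and \eqref{R1}, the segment $x,\dots,T^{q_n}x$ is $n$-regular outside a proportion $2N_nq_n^2/l_n\le4^{-n}$ of each cylinder. Therefore
\[
\|f_n(\tau_n^u\xi,k)-f_n(\xi,k)\|\le2\cdot4^{-n}\|F\|_\infty\qquad(0\le u<q_n).
\]
Put $g_n(w,k)=f_n((0,w),k)$. As $p_n$ generates $\Z/q_n\Z$, we get, uniformly,
\[
\mathbb E(F(\cdot,k)\mid x_n)=f_n(x_n,k-G_n)=g_n(w_n,k-G_n)+o(1).
\]
Thus for fixed $m$,
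\[
\mathbb E(F(\cdot,k)\mid x_m)=\lim_{n\to\infty}\mathbb E\big(g_n(w_n,\,k-G_{m+1}-w_{m+1}-\dots-w_{n-1})\mid x_m\big).
\]
The right side depends on $(x_m,k)$ only through $k-G_{m+1}$. Since $w_{n-1}$ is uniform and independent of the other variables, changing $k-G_{m+1}$ by $j$ changes the expectation by at most $2|j|\,\|F\|_\infty/N_{n-1}$. So the limit does not depend on $(x_m,k)$. Now let $m\to\infty$.
\end{proof}

\subsection{The extensions}
For $S\in\Erg$ define $T_S(x,y)=(Tx,S^{\varphi(x)}y)$ on $X\times Y$.

\begin{cor}\label{cor:mackey}
Let $B$ be an ergodic automorphism of a standard probability space $V$, and let $S\in\Erg$.
\begin{enumerate}
\item Let $S'$ be any automorphism of $Y$, and let $\psi:V\times X\times Y\to Y$ be measurable with $\psi\circ(B\times T_S)=S'^{\,\varphi}\psi$. Then $\psi(v,x,y)=\psi_0(y)$ for a map $\psi_0$ with $\psi_0S=S'\psi_0$.
\item $B\times T_S$ is ergodic. In particular, $T_S$ is weakly mixing.
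\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:erg} with $\mathcal H=L^2(V\times Y)$, with $U$ the composition with $B\times\id$, and with $F(x,k)(v,y)=S'^{-k}\psi(v,x,S^ky)\in[0,1]$. A vector fixed by $U$ depends only on $y$, and (1) follows. Taking $S'=\id$ shows that $B\times T_S$ is ergodic. Since $B$ is an arbitrary ergodic automorphism, $T_S$ is weakly mixing.
\end{proof}

We next describe $T_S$ by finite models. Put $y_n=S^{-G_n}y$. Then $y_n$ has law $\nu$, is independent of $x$, and is constant along $n$-regular segments. Also $y_n=S^{w_n}y_{n+1}$. Define
\[
\kappa_n(y)=\big(\lfloor2^nS^jy\rfloor\big)_{0\le j\le N_0+\dots+N_{n-1}}.
\]
This map takes values in a finite set $\Sigma_n$ that does not depend on $S$. Let $\nu_n^S$ be its law, and put
\[
z_n=(x_n,\kappa_n(y_n))\in E_n:=X_n\times\Sigma_n.
\]
We extend $\tau_n$ to $E_n$ by letting it fix the last coordinate. The following properties hold.
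\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} We have $z_n=\hat\pi_n(z_{n+1})$ for a map $\hat\pi_n$ independent of $S$. It applies $\pi_n$ to $x_{n+1}$. It shifts the tuple $\kappa_{n+1}(y_{n+1})$ by $w_n$, truncates it, and drops the last binary digit of each entry.
\item\label{P2} The sequence $(z_n)$ determines $(x,y)$, because $\lfloor2^ny\rfloor$ is the entry of $\kappa_n(y_n)$ with index $G_n$.
\item\label{P3} The law of $z_n$ is the product of the uniform law on $X_n$ with $\nu_n^S$. The label $w_{n+1}$ is independent of $z_n$.
\item\label{P4} Along an $n$-regular segment, $z_n$ moves by $\tau_n$.
\end{enumerate}
By \eqref{eq:reg}, \ref{P2} and \ref{P4}, $T_S^{q_n}\to\id$ weakly. Hence $T_S$ has zero entropy.

\section{Recovering $S$ from a Kakutani class}\label{sec:kakutani}

\subsection{Different labels cannot be matched}
The \emph{$m$-name} of an orbit segment is the sequence of values of $w_m$ along it. Put $\eta_m=\sum_{k\ge m}(1/N_k+q_k/l_k)$. By \eqref{R1}, $\eta_m\to0$.

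\begin{lem}\label{lem:sep}
Let $n\ge m$. Consider two $n$-regular segments with $\ell$ and $\ell'$ points and with different values of $w_n$. Every match between their $m$-names has at most $(\eta_m-\eta_n)(\ell+\ell')+q_n$ elements.
\end{lem}

\begin{proof}
For $n=m$ the only match is empty. Assume the claim for $n$, and take two $(n+1)$-regular segments with different values of $w_{n+1}$. Let $d$ and $d'$ be their run lengths. By symmetry we may assume $d\ge N_nd'$.

Group the pairs of a match according to the two runs that they connect. Since a match is monotone, different groups span disjoint subsegments. The number of groups is at most the total number of runs, hence at most $(\ell+\ell')/l_n+4$. By induction, the groups that connect runs with different values of $w_n$ contain altogether at most
\[
(\eta_m-\eta_n)(\ell+\ell')+q_n\big((\ell+\ell')/l_n+4\big)
\]
pairs.

To count the other pairs, fix a run of the first segment. Its partners span an interval $I$ in the second segment, and these intervals are disjoint for different runs. At most $|I|/N_n+d'$ points of $I$ have the same value of $w_n$ as the fixed run. Summing over at most $\ell/d+2$ runs gives at most $(\ell+\ell')/N_n+2d'$ pairs. The claim for $n+1$ follows, since $4q_n+2d'\le q_{n+1}$.
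\end{proof}

\subsection{Labels are eventually preserved}
Fix $B$ acting on $V$ as in Theorem~\ref{thm:criterion}, and fix an increasing generating sequence of finite partitions $\mathcal V_n$ of $V$. For $n\ge1$ put $J_n=nq_n$ and
\[
\omega_n(v,t)=\Big(t\bmod q_n,\ \big(\mathcal V_n(B^{t+u}v)\big)_{0\le u<J_n}\Big).
\]
Apply the ergodic theorem to the product of $B$ with a rotation of $\Z/q_n\Z$. It shows that for almost every $v$ the empirical distribution of $\omega_n(v,t)$, $0\le t<\ell$, converges as $\ell\to\infty$. So once $q_n$ is known, the following requirement holds for all sufficiently large $l_n$.
\begin{enumerate}[label=(R2)]
\item\label{R2} For all $v$ outside a set of measure $2^{-n}$ and all $\ell\ge l_n/n$, this empirical distribution is within $1/n$ of its limit.
\end{enumerate}
For the rest of this section we assume \eqref{R1} and \ref{R2}.

Let $S,S'\in\Erg$. Let $Q=B\times T_S$ and $Q'=B\times T_{S'}$ act on $Z=V\times X\times Y$ with the product measure $\mathbb P$. We regard $w_n$, $d_n$ and $G_n$ as functions on $Z$. Suppose that $\Psi:A\to A'$ is an isomorphism between first return maps $Q_A$ and $Q'_{A'}$.

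\begin{prop}\label{prop:labels}
For almost every $z\in A$ we have $w_n(\Psi z)=w_n(z)$ for all large $n$.
\end{prop}

\begin{proof}
By symmetry, it suffices to show that almost surely $w_{n+1}(z)>w_{n+1}(\Psi z)$ holds only finitely often. If it holds, the orbit of $z$ repeats itself for a time during which $w_n$ changes many times along the orbit of $\Psi z$. We show that this contradicts Lemma~\ref{lem:sep}.

\emph{Step 1: a finite code.} Put $a=\mathbb P(A)$ and $\gamma=a/\mathbb P(A')$. For $z\in A$ let $\varrho(z)$ be the return time of $\Psi z$ to $A'$, and put $\varrho=0$ off $A$. By Kac's formula, $\int\varrho\,d\mathbb P=\gamma$.

Choose $m$ with $\eta_m<a/(32\gamma)$. Define $\xi(z)=w_m(\Psi z)$ on $A$, and $\xi(z)=*$ off $A$. The finite partitions $c_n=(\mathcal V_n(v),z_n)$ increase and generate. So there is a function $\tilde\xi$ of some $c_k$ with $\mathbb P(\xi\ne\tilde\xi)<a/16$.

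By the ergodic theorem there are an integer $J^*$ and a set $\Gamma$ with $\mathbb P(\Gamma)>0.9$ such that, for all $z\in\Gamma$ and $J\ge J^*$:
\begin{itemize}
\item at least $aJ/2$ of the points $z,\dots,Q^{J-1}z$ lie in $A$;
\item at most $aJ/8$ of these points satisfy $\xi\ne\tilde\xi$;
\item the sum of $\varrho$ over these points is at most $2\gamma J$.
\end{itemize}

\emph{Step 2: typical points.} Fix a typical $z=(v,x,y)\in A$, and put $\sigma(t)=\sum_{0\le u<t}\varrho(Q^uz)$. Then $\Psi Q^tz=Q'^{\,\sigma(t)}\Psi z$ whenever $Q^tz\in A$. Moreover $\sigma(t)/t\to\gamma$, and the orbit of $z$ visits $\Gamma$ with frequency $\mathbb P(\Gamma)$. By the Borel--Cantelli lemma, the following hold for all large $n$.
\begin{enumerate}[label=(\roman*)]
\item The first $K_n$ steps of the orbits of $z$ and of $\Psi z$ are $(n+1)$-regular.
\item The first $\lfloor2^{-n}d_n(z)\rfloor$ steps of the orbit of $z$ are $n$-regular.
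\item The conclusion of \ref{R2} holds for $v$.
\end{enumerate}
Indeed, $\sum K_n/l_{n+1}<\infty$, and an $n$-break occurs in the range of (ii) with probability at most $2^{-n}+1/l_n$.

\emph{Step 3: two windows.} Suppose that $w_{n+1}(z)>w_{n+1}(\Psi z)$ for a large $n$. Put
\[
d=d_n(\Psi z),\quad \ell=\lfloor d/\gamma\rfloor,\quad J=J_n,\quad I_1=[0,\ell),\quad I_2=[3\ell,4\ell).
\]
Since $d\ge l_n$, we have $\ell\ge l_n/n$ and $J=o(\ell)$. Since $d_n(z)\ge N_nd\ge4^nd$, (ii) shows that the first $4\ell+J$ steps of the orbit of $z$ are $n$-regular.

The \emph{image window} of $t$ is the time interval $[\sigma(t),\sigma(t+J))$ in the orbit of $\Psi z$. It lies in $[0,1.1d]$ for $t\in I_1$, and in $[2.9d,4.1d]$ for $t\in I_2$. By (i), that orbit consists of runs of length $d$ up to time $K_n\ge12d$. Between a time in the first range and a time in the second, $w_n$ is increased at least once and at most five times. As $N_n>5$, it takes different values at these times.

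Call $t$ \emph{good} if $Q^tz\in\Gamma$ and the image window of $t$ contains no $n$-break. There are at most five $n$-breaks in $[0,4.1d]$, and each lies in at most $J$ image windows. So more than $80\%$ of the times in each of $I_1$ and $I_2$ are good. By (iii), the empirical distributions of $\omega_n(v,\cdot)$ on $I_1$ and on $I_2$ are within $8/n$ of each other. Hence there are good times $t_1\in I_1$ and $t_2\in I_2$ with $\omega_n(v,t_1)=\omega_n(v,t_2)$.

By \ref{P4}, $c_n(Q^{t_1+u}z)=c_n(Q^{t_2+u}z)$ for $0\le u<J$. The same equality then holds for $\tilde\xi$. By the definition of $\Gamma$, there are at least $aJ/2-2\cdot aJ/8=aJ/4$ values of $u$ with
\[
\xi(Q^{t_1+u}z)=\xi(Q^{t_2+u}z)\ne*.
\]
They give a match of size at least $aJ/4$ between the $m$-names of the two image windows. These windows are $n$-regular, have different values of $w_n$, and have at most $2\gamma J$ points each. Lemma~\ref{lem:sep} yields
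\[
aJ/4\le4\gamma J\eta_m+q_n<aJ/8+J/n,
\]
which is false for large $n$.
\end{proof}

\subsection{Construction of the isomorphism}

\begin{prop}\label{prop:rigid}
If $B\times T_S\sim B\times T_{S'}$, then $S\cong S'$.
\end{prop}

\begin{proof}
Let $\Psi$ be as above, and write $y(z)$ for the $Y$-coordinate of $z$. By Proposition~\ref{prop:labels}, $G_n(\Psi z)-G_n(z)$ is eventually equal to an integer $k(z)$. For $z\in A$ put $\psi(z)=S'^{-k(z)}y(\Psi z)$. Then for large $n$,
\[
S'^{-G_n(z)}\psi(z)=S'^{-G_n(\Psi z)}y(\Psi z).
\]
The right side is the coordinate $y_n$ of $\Psi z$ in the system $Q'$. For large $n$ it does not change when $z$ is replaced by its first return $Q^tz\in A$. It follows that $\psi(Q^tz)=S'^{\,\varphi^{(t)}(x)}\psi(z)$. Thus $\psi$ extends along orbits to a map on $Z$ with $\psi\circ Q=S'^{\,\varphi}\psi$.

We apply Corollary~\ref{cor:mackey}(1) to this map and to the analogous map for $\Psi^{-1}$. This gives $\psi_0,\psi_0':Y\to Y$ with $\psi_0S=S'\psi_0$ and $\psi_0'S'=S\psi_0'$ such that, on $A$,
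\begin{equation}\label{eq:psi}
y(\Psi z)=S'^{\,k(z)}\psi_0(y(z)),\qquad y(z)=S^{-k(z)}\psi_0'(y(\Psi z)).
\end{equation}
Let $C$ be an $S'$-invariant null set. Then $\psi_0^{-1}C$ is $S$-invariant. It cannot have full measure, by \eqref{eq:psi} and the non-singularity of $\Psi$, so it is null. Hence the $S'$-invariant measure $(\psi_0)_*\nu$ is absolutely continuous, and it equals $\nu$ by ergodicity. Likewise $\psi_0'$ preserves $\nu$.

By \eqref{eq:psi}, the $S$-invariant set $\{\psi_0'\psi_0=\id\}$ has positive measure, hence full measure. The same holds for $\{\psi_0\psi_0'=\id\}$. So $\psi_0$ is an isomorphism from $S$ to $S'$.
\end{proof}

\section{Building the reduction}\label{sec:reduction}

We now choose $(N_n)$ and $(l_n)$, independently of $S$, so that all the systems $T_S$ have models in $\D$. This is possible because only finitely many approximations need to be considered at each stage.

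\subsection{The construction process}
Put $\eps_n=2^{-n}$, $\alpha_n=p_n/q_n$ and $N_0=4$, so that $\alpha_{n+1}=\alpha_n+1/q_{n+1}$. Fix a sequence of sets $(O_j)$ that is dense in the measure algebra of $M$.

As soon as $\Sigma_n$ is defined, fix a finite ordered set of probability vectors on $\Sigma_n$ such that every probability vector is at distance less than $\eps_n$ from one of them. Let $\hat\nu_n^S$ be the first of them at distance less than $\eps_n$ from $\nu_n^S$. The \emph{$n$-history} $(\hat\nu_0^S,\dots,\hat\nu_n^S)$ is a Borel function of $S$ with finitely many values.

For each $n$-history choose a map $\chi_n:(0,1)^{d-1}\to W_n\times\Sigma_n$ whose law is the product of the uniform law with $\hat\nu_n^S$. In the coordinates of Fact~\ref{fact:abc}(1), define a $q_n$-labeling by
\[
\Lambda_n:M\to E_n,\qquad\Lambda_n(\theta,r)=(\lfloor q_n\theta\rfloor,\chi_n(r)).
\]
Then $\Lambda_n\circ R_{\alpha_n}=\tau_n\circ\Lambda_n$, and the law of $\Lambda_n$ is within $\eps_n$ of the law of $z_n$.

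We construct admissible maps $H_n$ that depend only on the $n$-history, starting from $H_0=\id$. We put
\[
f_n=H_nR_{\alpha_n}H_n^{-1},\qquad P_n=\Lambda_n\circ H_n^{-1}.
\]
Suppose that $N_0,\dots,N_n$, $l_0,\dots,l_{n-1}$ and all the maps $H_n$ have been chosen.

\emph{Choice of $N_{n+1}$.} We claim that for large $N_{n+1}$ there is an $R_{1/q_n}$-invariant map $\xi_n:M\to W_{n+1}$, uniform and independent of $\Lambda_n$, such that
\begin{equation}\label{eq:gen}
\text{for each $j\le n$, the set $H_n^{-1}O_j$ is within $\eps_n$ of a $(\Lambda_n,\xi_n)$-measurable set.}
\end{equation}
To see this, consider the partition of $[0,1/q_n)\times(0,1)^{d-1}$ generated by all $R_{1/q_n}$-translates of these sets. Say it has $b$ elements. Split each atom of $\Lambda_n$ in this domain into $N_{n+1}$ parts of equal measure, so that all but at most $b$ of the parts lie in a single element. Number the parts and extend periodically. The error is at most $b/N_{n+1}$. We fix one $N_{n+1}\ge4^{n+2}$ that works for all $n$-histories.

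\emph{Choice of $H_{n+1}$.} Now $W_{n+1}$, $\Sigma_{n+1}$ and the maps $\chi_{n+1}$ are defined. Consider
\[
\Lambda_n^+=(\hat\pi_n,w_{n+1})\circ\Lambda_{n+1}:M\to E_n\times W_{n+1}.
\]
This map does not depend on $l_n$. Indeed, if $\theta=(j+\vartheta)/q_n$ with $0\le\vartheta<1$, then $s=\lfloor K_n\vartheta\rfloor$ in \eqref{eq:pi}, and that formula uses $s$ only through $\lfloor s/l_n\rfloor=\lfloor3N_n^{N_{n+1}}\vartheta\rfloor$. The same description shows that $\Lambda_n^+$ is a $q_n$-labeling.

By \ref{P1} and \ref{P3}, the laws of $\Lambda_n^+$ and of $(\Lambda_n,\xi_n)$ are within $\eps_{n+1}$ and $\eps_n$, respectively, of the law of $(z_n,w_{n+1})$. For each $(n+1)$-history, Lemma~\ref{lem:label} gives an admissible $h_{n+1}$ commuting with $R_{1/q_n}$ such that $(\Lambda_n,\xi_n)\circ h_{n+1}=\Lambda_n^+$ outside a set of measure $2\eps_n$. Put $H_{n+1}=H_nh_{n+1}$. Then, whatever $l_n$ will be,
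\begin{equation}\label{eq:close}
\lambda\big\{(P_n,\ \xi_n\circ H_n^{-1})\ne(\hat\pi_n,w_{n+1})\circ P_{n+1}\big\}<2\eps_n.
\end{equation}

\emph{Choice of $l_n$.} We have
\[
f_n=H_{n+1}R_{\alpha_n}H_{n+1}^{-1},\qquad f_{n+1}=H_{n+1}R_{\alpha_n+1/q_{n+1}}H_{n+1}^{-1}.
\]
There are finitely many maps $H_{n+1}$, and none depends on $l_n$. So we can choose $l_n$ such that \eqref{R1} and \ref{R2} hold and $f_{n+1}$ is within $\eps_n$ of $f_n$ in $\D$ for every history.

In the smooth case we also define isotopies from the identity to $f_n$ by
\[
\Theta^0_t=\id,\qquad\Theta^{n+1}_t=\Theta_t^n\,H_{n+1}R_{t/q_{n+1}}H_{n+1}^{-1}\qquad(0\le t\le1).
\]
Regard them as diffeomorphisms of $[0,1]\times M$. We take $l_n$ so large that $\Theta^{n+1}$ is within $\eps_n$ of $\Theta^n$ in a complete $C^\infty$ metric.

This completes the induction. Define $\Phi(S)=\lim f_n\in\D$. The map $\Phi$ is Borel, as a pointwise limit of Borel maps. The same applies to the limiting isotopy.

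\subsection{Identification of the limit}

\begin{prop}\label{prop:real}
For every $S\in\Erg$, the diffeomorphism $\Phi(S)$ is isomorphic to $T_S$.
\end{prop}

\begin{proof}
Let $\hat\pi_{m,n}:E_n\to E_m$ be the composition of the projections. By \eqref{eq:close}, for almost every point the sequence $\hat\pi_{m,n}P_n$ is eventually constant in $n$. Call its limit $\bar P_m$. Then $\hat\pi_m\bar P_{m+1}=\bar P_m$ and $\lambda\{\bar P_n\ne P_n\}\le4\eps_n$.

The law of $\hat\pi_{m,n}P_n$ is within $\eps_n$ of the law of $z_m$, so $\bar P_m$ has exactly the law of $z_m$. By \ref{P2}, there is a measure-preserving map $P:M\to X\times Y$ with $z_m\circ P=\bar P_m$ for all $m$.

By \eqref{eq:gen} and \eqref{eq:close}, each $O_j$ with $j\le n$ is within $5\eps_n$ of a $\bar P_{n+1}$-measurable set. Thus $P$ generates the measure algebra of $M$, and it is an isomorphism of measure spaces.

Finally, $P_n\circ f_n=\tau_n\circ P_n$, while $z_n\circ T_S=\tau_n\circ z_n$ outside a set of measure $2/l_n$. So for $m\le n$,
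\[
\lambda\{\bar P_m\circ f_n\ne z_m\circ T_S\circ P\}\le8\eps_n+2/l_n.
\]
Since $f_n\to\Phi(S)$ uniformly and all these maps preserve $\lambda$, we have $\bar P_m\circ f_n\to\bar P_m\circ\Phi(S)$ in measure. Therefore $P\circ\Phi(S)=T_S\circ P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Proposition~\ref{prop:real} we may replace $\Phi(S)$ by $T_S$. Weak mixing and zero entropy were proved in Section~\ref{sec:twisted}. If $\psi_0$ conjugates $S$ to $S'$, then $\id\times\psi_0$ conjugates $T_S$ to $T_{S'}$, which gives (1). Part (2) is Proposition~\ref{prop:rigid}. The isotopy was constructed above.
\end{proof}

\section{Proof of Theorem~\ref{thm:mixing}}\label{sec:mixing}

\subsection{Lifting a diffeomorphism of the base}
Integer-valued cocycles are not smooth. However, those that count windings around a circle give rise to smooth skew products.

\begin{lem}\label{lem:lift}
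Let $g$ be an ergodic volume-preserving diffeomorphism of a compact manifold $M_0$. Let $u:M_0\to\T$ and $\delta:M_0\to\R$ be smooth, with $u\circ g=u+\delta$. Put $\wind=\lfloor\{u\}+\delta\rfloor$, where $\{u\}\in[0,1)$ represents $u$. Assume that $\wind\ge0$ and $\int\wind>0$.

Then there is a Borel map $S\mapsto F_S$ from $\Erg$ to the volume-preserving $C^\infty$ diffeomorphisms of $M_0\times M$ that satisfies \eqref{eq:univ}. Moreover, $F_S(x,p)=(gx,p)$ wherever $\delta(x)=0$, and $F_S$ is isomorphic to
\begin{equation}\label{eq:rokhlin}
(x,p)\mapsto(gx,f^{\wind(x)}p)
\end{equation}
for a weakly mixing zero-entropy automorphism $f=f_S$.
\end{lem}

\begin{proof}
Let $A=\{\wind>0\}$, and let $B$ be the tower of height $\wind$ over $g_A$. Take $f=\Phi(S)$ from Theorem~\ref{thm:criterion} for this $B$. Reparametrize the isotopy $\Theta_t$ from $\id$ to $f$ so that it is constant near both ends, and extend it to $t\in\R$ by $\Theta_{t+1}=\Theta_tf$. Put
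\[
F_S(x,p)=\big(gx,\ \Theta_{t+\delta(x)}\Theta_t^{-1}p\big),
\]
where $t\in\R$ is any representative of $u(x)$. The formula does not depend on the choice of $t$, so $F_S$ is a smooth volume-preserving diffeomorphism. The measurable map $(x,p)\mapsto(x,\Theta_{\{u(x)\}}p)$ conjugates \eqref{eq:rokhlin} to $F_S$. Hence $S\cong S'$ implies $F_S\cong F_{S'}$.

The map \eqref{eq:rokhlin} and the product $B\times f$ have the same first return map to $A\times M$, namely $(x,p)\mapsto(g_Ax,f^{\wind(x)}p)$. So $F_S$ is ergodic and $F_S\sim B\times\Phi(S)$. By Theorem~\ref{thm:criterion}(2), $F_S\sim F_{S'}$ implies $S\cong S'$.
\end{proof}

\subsection{Mixing with zero entropy}
We use two known results.

\begin{fact}[Kochergin \cite{Ko}; see also \cite{FFK}]\label{fact:koch}
There is a mixing area-preserving $C^\infty$ flow $(g_t)$ on $\T^2$ with one fixed point and the following description. Over a closed transversal $C$, it is the special flow over an irrational rotation $\theta\mapsto\theta+\alpha$ under a roof function $r$. This function is smooth on $\T\setminus\{0\}$ and satisfies $r''(\theta)\ge c_0\|\theta\|^{-2-\beta}$ near $0$, for some $c_0,\beta>0$.
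\end{fact}

\begin{fact}[Rudolph \cite{Ru}]\label{fact:rudolph}
A weakly mixing compact group extension of a mixing automorphism is mixing.
\end{fact}

The curve $C$ does not separate $\T^2$. Choose a smooth map $u:\T^2\to\T$ with $u^{-1}(0)=C$ that increases along the flow across $C$. Let $\delta_t(x)\in\R$ be the increment of $u$ along the orbit of $x$ from time $0$ to time $t$. For $t\ge0$, the integer $\wind_t=\lfloor\{u\}+\delta_t\rfloor$ counts the crossings of $C$ during $(0,t]$, so it is non-negative.

\begin{lem}\label{lem:mix}
If $f$ is weakly mixing, then the flow $\tilde g_t(x,p)=(g_tx,f^{\wind_t(x)}p)$ is mixing.
\end{lem}

\begin{proof}
It suffices to show that $\tilde g_1$ is mixing. For $|\zeta|=1$ consider the unitary group $V_t^\zeta a=\zeta^{\wind_t}\,a\circ g_t$ on $L^2(\T^2)$. We first show that if $V_1^\zeta$ has an eigenvector, then $\zeta\in e^{2\pi i\alpha\Z}$.

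In that case the whole group has an eigenvector, by the spectral theorem, and its modulus is constant. Passing to the transversal gives $c\in\R$ and a measurable function $a$ of modulus one with
\[
\zeta\,a(\theta+\alpha)=e^{icr(\theta)}a(\theta).
\]
Let $q$ run through the continued fraction denominators of $\alpha$. Iterating the equation shows that $|\int e^{icr^{(q)}}d\theta|\to1$. On the other hand, the points $-j\alpha$, $0\le j<q$, cut $\T$ into $q$ arcs of length at most $2/q$. On each arc $(r^{(q)})''\ge c_1q^{2+\beta}-c_2q$, with constants $c_1,c_2>0$. If $c\ne0$, van der Corput's lemma bounds the integral by $O(q\cdot q^{-1-\beta/2})\to0$. So $c=0$, and $\zeta\in e^{2\pi i\alpha\Z}$.

Hence for all but countably many $\zeta$, none of the operators $V_1^{\zeta^j}$, $j\ne0$, has an eigenvector. For such $\zeta$ the circle extension of $g_1$ by $\zeta^{\wind_1}$ is weakly mixing. By Fact~\ref{fact:rudolph} it is mixing, so $V_n^\zeta\to0$ weakly as $n\to\infty$.

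Let $b\in L^2(M)$ have mean zero. Then
\[
\langle(a\otimes b)\circ\tilde g_n,\ a'\otimes b'\rangle=\int\langle V_n^\zeta a,a'\rangle\,d\sigma_{b,b'}(\zeta),
\]
where the spectral measure $\sigma_{b,b'}$ of $f$ has no atoms. The integral tends to zero by dominated convergence. For constant $b$ we use that $g_1$ is mixing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}(1)]
Apply Lemma~\ref{lem:lift} to $g_1$, $u$ and $\delta_1$. The diffeomorphisms $F_S$ are mixing by Lemma~\ref{lem:mix}. Smooth surface flows have zero entropy, so the tower $B$ has zero entropy by Abramov's formula. So does $F_S\sim B\times\Phi(S)$.
\end{proof}

\subsection{Arbitrary manifolds}
We transfer the examples to other manifolds by the method of \cite{Ka79,BFK}. Let $D$ be the open unit disk.

\begin{fact}[Katok \cite{Ka79}]\label{fact:katok}
Let $b_0,b_1,\dots$ be positive continuous functions on $D$. There is an area-preserving Bernoulli $C^\infty$ diffeomorphism $k$ of $\overline D$ such that, for each $j$, the derivatives of $k-\id$ of order at most $j$ are bounded by $b_j$ near $\partial D$.
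\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}(2)]
Let $M'$ be the given manifold, of dimension $d\ge6$. It contains an open set of full measure diffeomorphic to $\R^d$. Removing a subspace of codimension two from $\R^{j+1}$ leaves $\R^j\times\T$. Repeating this gives an open set $O\subset M'$ of full measure and a diffeomorphism $\iota:D\times\T^{d-2}\to O$. Two volume forms with the same finite total volume on $D\times\T^{d-2}$ are diffeomorphic \cite{GS}, so we may assume that $\iota$ preserves normalized volume.

Since $\T^{d-2}$ is compact, we can choose the functions $b_j$ in Fact~\ref{fact:katok} so small that the following holds. In charts of $M'$, all derivatives of $\iota(k\times\id)\iota^{-1}-\id$ tend to zero on approaching $M'\setminus O$. Then $\iota(k\times\id)\iota^{-1}$ extends by the identity to a $C^\infty$ diffeomorphism of $M'$.

Choose $\psi\in C_c^\infty(D)$ with $\psi\ge0$ and $\psi\not\equiv0$. For any mixing flow $(\phi_t)$, the skew product $(v,p)\mapsto(kv,\phi_{\psi(v)}p)$ is mixing. This follows from dominated convergence, because $k$ is mixing and $\psi^{(n)}\to\infty$ almost everywhere. In particular $g(v,x)=(kv,g_{\psi(v)}x)$ is mixing on $M_0=\overline D\times\T^2$.

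Apply Lemma~\ref{lem:lift} to this $g$, the functions $u(x)$ and $\delta_{\psi(v)}(x)$, and $M=\T^{d-4}$. The resulting $F_S$ is isomorphic to the skew product over $k$ with $\phi_t=\tilde g_t$, so it is mixing by Lemma~\ref{lem:mix}. Outside the fixed compact set $\operatorname{supp}\psi\times\T^{d-2}$ it equals $k\times\id$. Hence $\iota F_S\iota^{-1}$ extends by the identity to a volume-preserving diffeomorphism of $M'$. This extension is isomorphic to $F_S$ and depends on $S$ in a Borel way.
\end{proof}

\begin{thebibliography}{FW19a}
\bibitem[AK]{AK} D.~Anosov and A.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. 23 (1970), 3--36.
\bibitem[BK1]{BK1} S.~Banerjee and P.~Kunde, \emph{Real-analytic AbC constructions on the torus}, Ergodic Theory Dynam. Systems 39 (2019).
\bibitem[BK2]{BK2} S.~Banerjee and P.~Kunde, \emph{Real-analytic realization of uniform circular systems and some applications}, arXiv:1705.05079.
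\bibitem[BG]{BG} Y.~Brenier and W.~Gangbo, \emph{$L^p$ approximation of maps by diffeomorphisms}, Calc. Var. Partial Differential Equations 16 (2003).
\bibitem[BFK]{BFK} M.~Brin, J.~Feldman and A.~Katok, \emph{Bernoulli diffeomorphisms and group extensions of dynamical systems with non-zero characteristic exponents}, Ann. of Math. 113 (1981).
\bibitem[FFK]{FFK} B.~Fayad, G.~Forni and A.~Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021).
\bibitem[Fe]{Fe} J.~Feldman, \emph{New $K$-automorphisms and a problem of Kakutani}, Israel J. Math. 24 (1976).
\bibitem[Fo]{Fo} M.~Foreman, \emph{The complexity of the structure and classification of dynamical systems}, arXiv:2203.10655.
\bibitem[FRW]{FRW} M.~Foreman, D.~Rudolph and B.~Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. 173 (2011).
\bibitem[FW04]{FW04} M.~Foreman and B.~Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. 6 (2004).
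\bibitem[FW19a]{FW19a} M.~Foreman and B.~Weiss, \emph{A symbolic representation for Anosov--Katok systems}, J. Anal. Math. 137 (2019).
\bibitem[FW19b]{FW19b} M.~Foreman and B.~Weiss, \emph{From odometers to circular systems: a global structure theorem}, J. Mod. Dyn. 15 (2019).
\bibitem[FW22]{FW22} M.~Foreman and B.~Weiss, \emph{Measure preserving diffeomorphisms of the torus are unclassifiable}, J. Eur. Math. Soc. 24 (2022).
\bibitem[GK1]{GK1} M.~Gerber and P.~Kunde, \emph{Non-classifiability of ergodic flows up to time change}, arXiv:2109.06086.
\bibitem[GK2]{GK2} M.~Gerber and P.~Kunde, \emph{Non-classifiability of Kolmogorov diffeomorphisms up to isomorphism}, arXiv:2307.13823.
\bibitem[GK3]{GK3} M.~Gerber and P.~Kunde, \emph{Non-classifiability of mixing zero-entropy diffeomorphisms up to isomorphism}, arXiv:2509.09003.
\bibitem[GS]{GS} R.~Greene and K.~Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. 255 (1979).
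\bibitem[GuK]{GuK} R.~Gunesch and P.~Kunde, \emph{Weakly mixing diffeomorphisms preserving a measurable Riemannian metric are dense in $\mathcal A_\alpha(M)$ for arbitrary Liouvillean number $\alpha$}, arXiv:1512.00075.
\bibitem[Hj]{Hj} G.~Hjorth, \emph{On invariants for measure preserving transformations}, Fund. Math. 169 (2001).
\bibitem[Ka79]{Ka79} A.~Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).
\bibitem[Ka80]{Ka80} A.~Katok, \emph{Smooth non-Bernoulli $K$-automorphisms}, Invent. Math. 61 (1980).
\bibitem[KS]{KS} A.~Katok and A.~Stepin, \emph{Approximations in ergodic theory}, Russian Math. Surveys 22 (1967).
\bibitem[Ke]{Ke} A.~Kechris, \emph{On the concept of $\mathbf\Pi^1_1$-completeness}, Proc. Amer. Math. Soc. 125 (1997).
\bibitem[Ko]{Ko} A.~Kochergin, \emph{Mixing in special flows over a shifting of segments and in smooth flows on surfaces}, Mat. Sb. 96 (1975).
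\bibitem[Ku]{Ku} P.~Kunde, \emph{Anti-classification results for weakly mixing diffeomorphisms}, arXiv:2303.12900.
\bibitem[LL]{LL} M.~Lema\'nczyk and E.~Lesigne, \emph{Ergodicity of Rokhlin cocycles}, J. Anal. Math. 85 (2001).
\bibitem[LP]{LP} M.~Lema\'nczyk and F.~Parreau, \emph{Lifting mixing properties by Rokhlin cocycles}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem[Ne]{Ne} J.~von Neumann, \emph{Zur Operatorenmethode in der klassischen Mechanik}, Ann. of Math. 33 (1932).
\bibitem[OAI]{OAI} OpenAI, \emph{A zero-entropy system without a smooth positive-volume model}, preprint (2026), github.com/openai/math.
\bibitem[Ru]{Ru} D.~Rudolph, \emph{$k$-fold mixing lifts to weakly mixing isometric extensions}, Ergodic Theory Dynam. Systems 5 (1985).
\end{thebibliography}

\end{document}
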